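\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Nrd}{Nrd}
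\DeclareMathOperator{\Trd}{Trd}

\begin{document}
\title[Stable rationality of del Pezzo fibrations]{A criterion for stable rationality of sextic del Pezzo fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the stably rational members of a smooth family of fourfolds, fibered in del Pezzo surfaces over the plane and indexed by pairs of elliptic curves. They coincide with the rational members and form a dense countable union of modular curves.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}
In this paper we decide rationality and stable rationality for every member of a smooth family of fourfolds in which these properties vary. The fourfolds are del Pezzo fibrations of degree $6$ over $\PP^2$. After a cubic base change, they become birational to involution surface bundles, in the sense of Kresch and Tschinkel \cite{KTinv}, over an abelian surface.

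Hassett, Pirutka, and Tschinkel \cite{HPT} found a smooth family of quadric surface bundles over $\PP^2$ whose very general member is not stably rational, while a dense set of members is rational. Rationality comes from the vanishing of a Brauer class on the discriminant double cover. Further families with varying stable rationality are given in \cite{Sch} and \cite{HKT}, and by \cite{EGFS} together with \cite{TZ}. The stably rational locus is always a countable union of closed subsets \cite{NS}, \cite{KoT}. In none of these works is the locus identified, since the failure of stable rationality is proved by degeneration, with no control over the exceptional members.

One would like to know when the vanishing of the Brauer class is necessary, as well as sufficient. We prove this for fibrations in sextic del Pezzo surfaces, studied in \cite{AHTV} and \cite{KTsextic}, when the Brauer class lives on an abelian surface. The results differ from the ones above in three ways:
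\begin{itemize}
\item The obstruction is computed on the given fourfold, with no degeneration (Theorem \ref{thm.obstruction}).
\item There is no genericity hypothesis for products of elliptic curves, so the stably rational locus is found exactly (Theorem \ref{thm.family}).
\item The criterion holds over $\overline{\Q}$ and $\overline{\F}_p$. Stable rationality of fourfolds is thus not deformation invariant over $\overline{\F}_p$, for almost all $p$ (Theorem \ref{thm.Fp}).
\end{itemize}

Throughout, $k$ is an algebraically closed field of characteristic different from $2$ and $3$. Cohomology is \'etale, with coefficients in $\Z/2\Z$ unless others are shown. A sextic del Pezzo surface over a field $K$ determines a $2$-torsion Brauer class over a cubic \'etale $K$-algebra and a $3$-torsion Brauer class over a quadratic one; see Section \ref{sec:generic}.

\begin{defi}
\label{defn.type}
Let $T$ be a smooth projective surface over $k$, with a dominant rational map $T\dashrightarrow\PP^2$ of degree $3$, and let $\beta\in\Br(T)[2]$. A \emph{del Pezzo fibration of type $(T,\beta)$} is a projective fourfold $X$ with a morphism to $\PP^2$, whose generic fiber is a sextic del Pezzo surface with cubic algebra $k(T)$, with $2$-torsion class $\beta$, and with trivial $3$-torsion class.
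\end{defi}

Such fibrations exist for all $(T,\beta)$ (Proposition \ref{prop.exist}). We may take for $T$ any product of two elliptic curves \cite{Lee}, or a general $(1,2)$-polarized complex abelian surface \cite{TY}.

\begin{theo}
\label{thm.main}
Let $A$ be an abelian surface over $k$ and $X$ a del Pezzo fibration of type $(A,\beta)$. Suppose that $A$ has an isogeny of odd degree to a product of elliptic curves, or that $k=\C$ and $A$ is not of CM type. Then the following are equivalent:
\begin{itemize}
\item[(i)] $\beta=0$;
\item[(ii)] $X$ is rational;
\item[(iii)] $X$ is stably rational;
\item[(iv)] $X$ is retract rational;
\item[(v)] $H^3_{\nr}(F(X)/F)=0$ whenever $F$ is the function field of a curve over $k$.
\end{itemize}
For smooth $X$, they are also equivalent to the universal triviality of $\CH_0(X)$.
\end{theo}

For $\lambda$ in $\Lambda:=\PP^1\smallsetminus\{0,1,\infty\}$, let $E_\lambda$ be the curve $y^2=x(x-1)(x-\lambda)$, with the basis $(0,0)$, $(1,0)$ of $E_\lambda[2]$. Our second main result, Theorem \ref{thm.family}, gives a smooth projective family of fourfolds over a surface \'etale over $\Lambda\times\Lambda$. The fiber over a point above $(\lambda,\mu)$ is stably rational if and only if it is rational, if and only if some isogeny $E_\lambda\to E_\mu$ respects the two bases.

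Our approach is to attach an unramified class of degree $3$ to a family of line bundles on $T$, and to show that it is nonzero using the Galois cohomology of involution surfaces. The construction of unramified classes from classes on the base of a fibration goes back to Colliot-Th\'el\`ene and Ojanguren \cite{CTO}. The use of such classes over extensions of the ground field is taken from \cite{ACTP} and \cite{Voi}. The final step asks whether a map on $2$-torsion is induced by a correspondence. Conditions of this kind appear in the work of Benoist and Ottem \cite{BO} on the integral Hodge conjecture, and of Colliot-Th\'el\`ene and Pirutka \cite{CTP} on real quadric surface bundles. Related obstructions, coming from Brauer classes on abelian varieties, are due to Hotchkiss \cite{Hot}.

\section{Generic fibers}
\label{sec:generic}
In this section we recall the classification of sextic del Pezzo surfaces and compute the kernel of restriction to the function field in degree $3$.

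Let $K$ be a field of characteristic different from $2$ and $3$, and $Y$ a sextic del Pezzo surface over $K$. Geometrically, $Y$ has three conic fibrations and two contractions to the plane. The former define a cubic \'etale algebra $L$ and a conic over $L$, with class $\beta\in\Br(L)[2]$. The latter define a quadratic \'etale algebra $M$ and a Brauer-Severi surface over $M$, with class $\gamma\in\Br(M)[3]$. These data are compatible with extension of $K$. We use two facts, from \cite[\S\S 2--3]{Blunk} and \cite[Prop.\ 8]{AHTV}.
\begin{itemize}
\item[(a)] Given $L$ and $M$, classes $\beta$ and $\gamma$ of Azumaya algebras of degrees $2$ and $3$ come from a sextic del Pezzo surface if and only if both corestrict to $0$ in $\Br(K)$ and both are split by $L\otimes_KM$.
\item[(b)] $Y$ has a $K$-point if and only if it is $K$-rational, if and only if $\beta=0$ and $\gamma=0$.
\end{itemize}

\begin{prop}
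\label{prop.exist}
For $(T,\beta)$ as in Definition \ref{defn.type}, there exists a del Pezzo fibration of type $(T,\beta)$.
\end{prop}

\begin{proof}
Put $K=k(\PP^2)$ and $L=k(T)$. The class $\cor_{L/K}(\beta)$ is unramified on $\PP^2$, hence zero. Since $L$ is a $C_2$-field, $\beta$ has index at most $2$. A quaternion algebra over a cubic extension $L/K$ with trivial corestriction has the form $(a,x)$ with $a\in K^\times$ and $x\in L^\times$ \cite[Prop.\ 43.9]{KMRT}. We apply (a) with $M=K[t]/(t^2-a)$ and $\gamma=0$, and take a projective model over $\PP^2$.
\end{proof}

Let $L'/L$ be a quadratic \'etale algebra over a field, and $C'$ a conic over $L'$ with class $\beta'$. The restriction of scalars $I=R_{L'/L}(C')$ is an involution surface \cite[\S 2]{KTinv}. Peyre's theorem on twisted flag varieties \cite{Peyre}, applied to $I$, is the exact sequence
\[
L'^\times\to\ker\big(H^3(L,\Q/\Z(2))\to H^3(L(I),\Q/\Z(2))\big)\to\CH^2(I)_{\mathrm{tors}}\to 0,
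\]
where the first map is $g\mapsto\cor_{L'/L}(\beta'\cup(g))$. For a smooth surface, the map $\CH^2\to K_0$ is injective, as its composite with $c_2$ is $-1$. The group $K_0(I)$ is torsion-free \cite{Panin}, so the last term vanishes. By the Merkurjev-Suslin theorem, $H^3(L)$ injects into $H^3(L,\Q/\Z(2))$. Therefore
\begin{equation}
\label{eqn.involution}
\ker\big(H^3(L)\to H^3(L(I))\big)=\{\cor_{L'/L}(\beta'\cup(g))\mid g\in L'^\times\}.
\end{equation}

\begin{prop}
\label{prop.kernel}
Suppose that the cubic algebra $L$ of $Y$ is a field and $\gamma=0$. Then
\[
\ker\big(H^3(K)\to H^3(K(Y))\big)=\{\cor_{L/K}(\beta\cup(f))\mid f\in L^\times\}.
\]
\end{prop}

\begin{proof}
By (b), $\beta$ is split by $L\otimes_KK(Y)$. So the right-hand side is contained in the kernel.

For the converse, write $L\otimes_KL=L\times L'$, and let $j_1$, $j_2\colon L\to L'$ be the two embeddings. We view $L'$ as a quadratic $L$-algebra by $j_1$. Let $I$ be the involution surface over $L$ given by $\beta':=j_2(\beta)$, and put $N=L(I)$. The cubic algebra of $Y_N$ is $N\times(L'\otimes_LN)$, and the $2$-torsion class is $(\beta_N,\beta'_N)$. The second component vanishes because $I(N)\neq\emptyset$. The corestriction to $N$ is zero, so the first component vanishes as well. By (b), $Y_N$ is rational.

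If $\xi\in H^3(K)$ vanishes in $K(Y)$, it follows that $\xi_N=0$. By \eqref{eqn.involution}, $\xi_L=\cor_{j_1}(\beta'\cup(g))$ for some $g\in L'^\times$. Corestricting to $K$ and using the projection formula for $j_2$, we get
\[
\xi=3\xi=\cor_{L'/K}(j_2(\beta)\cup(g))=\cor_{L/K}(\beta\cup(f)),
\]
where $f$ is the norm of $g$ along $j_2$.
\end{proof}

\section{Unramified classes}
\label{sec:unramified}
In this section we obtain a necessary condition for stable rationality, valid for any surface $T$ as in Definition \ref{defn.type}.

Let $F$ be an extension of $k$. The group $H^3_{\nr}(F(X)/F)$ consists of the classes in $H^3(F(X))$ with zero residue at each discrete valuation that is trivial on $F$. It is equal to $H^3(F)$ if $X$ is retract rational, or if $X$ is smooth and projective with universally trivial $\CH_0$ \cite[\S 2]{Mer}. We take $F=k(B)$, where $B$ is a smooth projective curve. Then $F$ has cohomological dimension $1$, and $H^3(F)=0$.

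By the Kummer sequence, $\beta$ lifts to a class $b\in H^2(T)$, and $\beta=0$ if and only if $b$ is the class of a divisor. The $2$-torsion of the Picard variety $\Pic^0(T)$ is a subgroup of $H^1(T)$. A line bundle $\cL$ on $T\times B$ defines a map
\begin{equation}
\label{eqn.theta}
\theta_{b,\cL}\colon\Pic^0(T)[2]\to\Pic^0(B)[2],\qquad
x\mapsto\pr_{B*}\big(\pr_T^*(x\cup b)\cup c_1(\cL)\big).
\end{equation}

\begin{theo}
\label{thm.obstruction}
Let $X$ be a del Pezzo fibration of type $(T,\beta)$, and let $B$ be a smooth projective curve over $k$ with function field $F$. Suppose that $H^3_{\nr}(F(X)/F)=0$. Then, for every line bundle $\cL$ on $T\times B$, the map $\theta_{b,\cL}$ is the restriction of a homomorphism of abelian varieties
\[ \Pic^0(T)\to\Pic^0(B). \]
\end{theo}

\begin{proof}
We start by making the triple cover finite. It gives a rational map from $\PP^2$ to the Hilbert scheme of three points on $T$, which becomes a morphism on a smooth blow-up $S$ of $\PP^2$. Normalizing the pullback of the universal subscheme, we get a normal projective surface $T'$ with morphisms
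\[ \psi\colon T'\to S,\qquad\varrho\colon T'\to T, \]
where $\psi$ is finite of degree $3$ and $\varrho$ is birational. We keep these names after base change to $F$.

For a prime divisor $D'$ on $T'_F$, let $\beta(D')\in H^2(F(D'))$ be the value of $\varrho^*\beta$ at the generic point of $D'$. To a Weil divisor $Z=\sum m_{D'}D'$ on $T'_F$ we attach
\[
r(Z)\in\bigoplus_DH^2(F(D)),\qquad
r(Z)_D:=\sum_{\psi(D')=D}m_{D'}\cor_{F(D')/F(D)}\beta(D'),
\]
where $D$ runs over the prime divisors on $S_F$. Let $\partial$ denote the differential of the Gersten complex of $S_F$. Residues commute with corestriction \cite{Rost}, so
\begin{equation}
\label{eqn.residue}
r(\dv f)=\partial\big(\cor_{F(T)/F(S)}(\beta\cup(f))\big)\qquad\text{for $f\in F(T)^\times$}.
\end{equation}
From now on, $Z$ is the divisor of a nonzero rational section of the pullback of $\cL$ to $T'_F$.

\emph{Step 1. There is a class $\xi\in H^3(F(S))$ with $\partial\xi=r(Z)$.}
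Let $s$ be any point of $S_F$. The preimage of $\Spec(\cO_{S_F,s})$ under $\psi$ is semilocal, so $Z$ agrees there with $\dv(f_s)$, for some $f_s\in F(T)^\times$. By \eqref{eqn.residue}, $r(Z)$ is locally a boundary. It is therefore a cycle, and has a class in $H^1(S_F,\cH^3)$.

On a surface, no differential of the Bloch-Ogus spectral sequence \cite{BlOg} enters or leaves this term. Thus $H^1(S_F,\cH^3)$ injects into the quotient of $H^4(S_F)$ by the classes of zero-cycles. Now $F$ has cohomological dimension $1$, and $H^3(S)=0$ since $S$ is rational. By the Hochschild-Serre spectral sequence, $H^4(S_F)$ is generated by the class of a rational point. So $H^1(S_F,\cH^3)=0$, and $\xi$ exists.

\emph{Step 2. The image of $\xi$ in $H^3(F(X))$ is unramified.}
Let $v$ be a discrete valuation of $F(X)$, trivial on $F$, with center $s\in S_F$. The class
\[ \xi_s:=\xi-\cor_{F(T)/F(S)}(\beta\cup(f_s)) \]
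has no residue along any divisor through $s$. By \cite{BlOg}, it comes from $H^3(\cO_{S_F,s})$. Its image in $H^3(F(X))$ then comes from the valuation ring of $v$, and has zero residue at $v$. By the easy inclusion in Proposition \ref{prop.kernel}, $\xi$ and $\xi_s$ have the same image in $H^3(F(X))$.

\emph{Step 3. A relation in $\Pic(T_F)$.}
By hypothesis and Step 2, $\xi$ vanishes in $H^3(F(X))$. Proposition \ref{prop.kernel}, with $K=F(S)$ and $L=F(T)$, gives $f\in F(T)^\times$ with $\xi=\cor(\beta\cup(f))$. We replace $Z$ by $Z-\dv f$, and then have
\[ r(Z)=0. \]
Call a prime divisor on $T'_F$ or $T_F$ \emph{split} if $\beta$ vanishes at its generic point. By Tsen's theorem, prime divisors defined over $k$ are split. We claim that, modulo $2$, the divisor $Z$ is a sum of split divisors and a pullback from $S_F$.

Let $Z_D=\sum m_iD_i$ be the part of $Z$ lying over a prime divisor $D\subset S_F$, where the $D_i$ are all the components of $\psi^{-1}(D)$. If $D$ is defined over $k$, then so are the $D_i$, and they are split. Otherwise, the generic point of $D$ maps to the generic point of $S$. Then $\psi$ is \'etale over it, $\psi^*D=\sum D_i$, and
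\[ \prod_iF(D_i)=k(T)\otimes_{k(S)}F(D). \]
Put $c_i:=\cor_{F(D_i)/F(D)}\beta(D_i)$. We have $\sum c_i=0$, because $\beta$ corestricts to zero in $\Br(k(S))$. We also have $\sum m_ic_i=r(Z)_D=0$. If all $m_i$ have the same parity, then $Z_D$ is $0$ or $\psi^*D$ modulo $2$. If not, parity divides the indices into two nonempty sets, and the sum of the $c_i$ over each set is zero. The degrees $[F(D_i):F(D)]$ add up to $3$, so one of the sets consists of a single index $j$, with $F(D_j)=F(D)$. Then $\beta(D_j)=c_j=0$. So $D_j$ is split, and $Z_D$ is $D_j$ or $D_j+\psi^*D$ modulo $2$. The claim follows.

Every divisor on $S_F$ is linearly equivalent to one defined over $k$, and the pullback of the latter has split components. Applying $\varrho_*$, we find that the class of $\cL$ in $\Pic(T_F)/2$ is a sum of classes of split divisors.

\emph{Step 4. The homomorphism.}
Taking closures, we write
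\[ [\cL]=\sum_j[W_j]+\sum_l[T\times\{t_l\}]\qquad\text{in $\Pic(T\times B)/2$}, \]
where $\pr_T^*\beta$ vanishes at the generic point of each surface $W_j$. The fibers $T\times\{t_l\}$ contribute zero to \eqref{eqn.theta}. Let $\nu\colon\widetilde{W}_j\to T\times B$ be a resolution of singularities of $W_j$. The Brauer group of $\widetilde{W}_j$ injects into that of its function field, so $\nu^*\pr_T^*b$ is the class of a divisor. Hence
\[ \pr_T^*b\cup[W_j]=\nu_*\nu^*\pr_T^*b \]
is the class of a $1$-cycle on $T\times B$. It follows that $\theta_{b,\cL}$ is a sum of maps $q_*p^*$, where $p\colon\Gamma\to T$ and $q\colon\Gamma\to B$ are morphisms from a smooth projective curve. Such a map is zero if $q$ is constant. Otherwise it is the restriction to $2$-torsion of $\mathrm{Nm}_q\circ p^*\colon\Pic^0(T)\to\Pic^0(B)$.
\end{proof}

\section{Brauer classes on abelian surfaces}
\label{sec:abelian}
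In this section we show that, for the abelian surfaces in Theorem \ref{thm.main}, the conclusion of Theorem \ref{thm.obstruction} forces $\beta$ to vanish.

\subsection{Products}
\label{ss.products}
Let $E$ and $E'$ be elliptic curves, identified with their Picard varieties. A class $b\in H^2(E\times E')$ induces
\[ \varphi_b\colon E[2]\to E'[2],\qquad x\mapsto\pr_{E'*}(\pr_E^*x\cup b). \]
By the K\"unneth formula, $b\mapsto\varphi_b$ maps onto $\Hom(E[2],E'[2])$, with kernel spanned by the classes of the two factors. The N\'eron-Severi group is generated by the factors and the graphs of homomorphisms. So, as in \cite{SZ},
\begin{equation}
\label{eqn.Brproduct}
\Br(E\times E')[2]=\Hom(E[2],E'[2])/\mathrm{im}\big(\Hom(E,E')\big).
\end{equation}

\begin{prop}
\label{prop.product}
Let $g\colon A\to E\times E'$ be an isogeny of odd degree and $X$ a del Pezzo fibration of type $(A,\beta)$, with $\beta\neq0$. Then $H^3_{\nr}(F(X)/F)\neq0$ for $F=k(E')$.
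\end{prop}

\begin{proof}
The map $g^*$ is bijective on cohomology, so $\beta$ is represented by $g^*b$ for some $b\in H^2(E\times E')$. Take $B=E'$, and let $\cL$ be the pullback to $A\times E'$ of the line bundle of the diagonal in $E'\times E'$. For $x\in E[2]$, the projection formula gives
\[ \theta_{g^*b,\cL}(g^*\pr_E^*x)=\deg(g)\,\pr_{E'*}(\pr_E^*x\cup b)=\varphi_b(x). \]
If $H^3_{\nr}(F(X)/F)$ were zero, then by Theorem \ref{thm.obstruction}, $\varphi_b$ would come from a homomorphism $E\to E'$. By \eqref{eqn.Brproduct}, we would have $\beta=0$.
\end{proof}

\subsection{Surfaces not of CM type}
\label{ss.nonCM}
Here $k=\C$, and $H:=H^1(A,\Z)$. By a \emph{Hodge form} we mean a bilinear form on $H$ that is invariant under the complex structure of $H\otimes\mathbb{R}$. The integral alternating Hodge forms are those of the shape $(x,y)\mapsto\int_Ac\cup x\cup y$, with $c$ the class of a divisor.

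\begin{lemm}
\label{lem.forms}
Suppose that $A$ is not of CM type. Let $h$ be an integral Hodge form whose reduction modulo $2$ is alternating. Then $h$ is congruent modulo $2$ to an integral alternating Hodge form.
\end{lemm}

\begin{proof}
The Hodge forms $(h-h^t)/2$ and $\kappa:=(h+h^t)/2$ are integral, with sum $h$. The first is alternating. The second is symmetric, and $q(x):=\kappa(x,x)/2$ takes integer values. It suffices to treat $\kappa$, and we may assume that $\kappa\not\equiv0$ modulo $2$.

Let $R$ be the endomorphism algebra of the Hodge structure $H_\Q$. A polarization identifies rational Hodge forms with elements of $R$, and the symmetric ones with elements that are skew for the Rosati involution. Since $A$ is not of CM type, $R$ is one of the following \cite[Chap.\ 5 and 9]{BL}.
\begin{itemize}
\item $\Q$, $\Q\times\Q$, or a real quadratic field. There is no nonzero skew element, so this case does not occur.
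\item The product of $\Q$ and an imaginary quadratic field. Nonzero skew elements have rank $2$.
\item An indefinite quaternion algebra over $\Q$, possibly split. The skew elements form a line, spanned by an invertible element.
\end{itemize}
In the second case, the quotient of $H$ by the radical of $\kappa$ is a Hodge structure of rank $2$. Its determinant form is a Hodge form, and reduces to the only nonzero alternating form modulo $2$. So its pullback to $H$ is congruent to $\kappa$.

In the third case, $\kappa$ is nondegenerate. Adjunction with respect to $\kappa$ is an involution of $R$ that fixes only the scalars, because the symmetric Hodge forms make up a line. It is therefore the canonical involution $d\mapsto\bar d$, and
\[ q(dx)=\Nrd(d)q(x),\qquad\kappa(x,dx)=\Trd(d)q(x). \]
Choose $e$, $f\in H$ with $\kappa(e,f)$ odd. Exchanging them, or replacing $e$ by $e+f$, we may assume that $q(e)\neq0$. The map $R\to H_\Q$, $d\mapsto de$, is then a similarity of nondegenerate quadratic spaces of dimension $4$. So $f=de$ for some $d\in R$. The element $u:=q(e)(d-\bar d)$ satisfies $\bar u=-u$ and
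\[ u^2=\kappa(e,f)^2-4q(e)q(f)=:m, \]
an odd integer. Thus $\omega(x,y):=\kappa(ux,y)$ is a rational alternating Hodge form.

Over $\Z_{(2)}$, the plane $P$ spanned by $e$ and $f$ is unimodular for $\kappa$, so $H\otimes\Z_{(2)}=P\oplus P^\perp$. The element $u$ preserves $P_\Q=\Q[d]e$, hence also $P_\Q^\perp$. So the two planes are orthogonal for $\omega$ as well. On each plane $u$ is skew-adjoint, hence has trace $0$ and determinant $-m$. For a basis $x$, $y$ of either plane, taking determinants gives
\[ \omega(x,y)^2=m\big(\kappa(x,y)^2-4q(x)q(y)\big). \]
Therefore $\omega(x,y)$ lies in $\Z_{(2)}$ and is congruent to $\kappa(x,y)$ modulo $2$. An odd multiple of $\omega$ is the required form.
\end{proof}

\begin{prop}
\label{prop.nonCM}
Let $A$ be a complex abelian surface, not of CM type, and $X$ a del Pezzo fibration of type $(A,\beta)$, with $\beta\neq0$. Let $i\colon B\to\widehat{A}$ be a very general hyperplane section of the dual surface. Then $H^3_{\nr}(F(X)/F)\neq0$ for $F=\C(B)$.
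\end{prop}

\begin{proof}
We first show that every morphism of Hodge structures $H\to H^1(B,\Z)$ factors through $i^*H^1(\widehat{A},\Z)$. As $B$ is very general, the lattice of such morphisms is stable under monodromy. Monodromy preserves a positive definite form on this lattice, and so acts through a finite group. A class $y$ in the image of such a morphism is thus fixed by a positive power of each Picard-Lefschetz transformation. This means that $y$ vanishes on all vanishing cycles. These generate the kernel of the surjection $H_1(B,\Z)\to H_1(\widehat{A},\Z)$ \cite[Chap.\ 2--3]{VoiBook}, so $y\in i^*H^1(\widehat{A},\Z)$. The surjectivity shows, too, that $i^*$ is injective modulo $2$.

The class of the Poincar\'e bundle identifies $H^1(\widehat{A},\Z)$ with $H^\vee$. Let $\cL$ be the restriction of this bundle to $A\times B$. Then $\theta_{b,\cL}(x)$ is the image under $i^*$ of the functional $y\mapsto\int_Ab\cup x\cup y$.

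Suppose that $H^3_{\nr}(F(X)/F)=0$. By Theorem \ref{thm.obstruction}, $\theta_{b,\cL}$ lifts to a morphism of Hodge structures $H\to H^1(B,\Z)$. By the above, there is an integral Hodge form $h$ with
\[ h(x,y)\equiv\int_Ab\cup x\cup y\pmod 2. \]
The right-hand side is alternating. By Lemma \ref{lem.forms} and Poincar\'e duality, $b$ is the class of a divisor, contrary to $\beta\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
If $\beta=0$, the generic fiber is rational over $k(\PP^2)$, by (b) in Section \ref{sec:generic}. So (i) implies (ii). The implications from (ii) to (iii), from (iii) to (iv), and, for smooth $X$, from (iii) to universal triviality of $\CH_0$ are standard. Each of the last two properties implies (v), as recalled in Section \ref{sec:unramified}. Finally, (v) implies (i) by Propositions \ref{prop.product} and \ref{prop.nonCM}.
\end{proof}

\section{Existence of smooth families}
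\label{sec:families}
We now put the fibrations in families. The triple covers that we need were found by Lee \cite{Lee}. We recall the construction, in the form given by Huang, Jiang, and Yang \cite[\S 4.1]{HJY}, to make clear that it applies over $k$.

\begin{lemm}
\label{lem.Lee}
For any elliptic curves $E$ and $E'$ over $k$, there is a dominant rational map $E\times E'\dashrightarrow\PP^2$ of degree $3$.
\end{lemm}

\begin{proof}
Choose points $P_i\in E$ and $Q_i\in E'$ of order $9$, indexed by $i\in\Z/3\Z$, with $P_{i+1}=-2P_i$ and $Q_{i-1}=-2Q_i$. There are sections $x_i$ of $\cO_E(3\cdot0)$ and $y_i$ of $\cO_{E'}(3\cdot0)$ with divisors $2P_i+P_{i+1}$ and $2Q_i+Q_{i-1}$. The products $x_iy_i$ span a net in a class of self-intersection $18$. Its base points lie among the $(P_i,Q_j)$. In local coordinates $u$, $v$ on the factors, the base ideal is $(u,u^2v^2,v)$ for $j=i$, it is $(uv,u^2,v^2)$ for $j=i+1$, and it is the unit ideal for $j=i-1$. After blowing up the six base points, the net is free, of self-intersection $18-3\cdot1-3\cdot4=3$.
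\end{proof}

We say that $\lambda$, $\mu\in\Lambda$ are \emph{linked} if there is an isogeny $E_\lambda\to E_\mu$ sending $(0,0)$ to $(0,0)$ and $(1,0)$ to $(1,0)$. Such an isogeny has odd degree. The linked pairs form a countable union of modular curves in $\Lambda\times\Lambda$.

\begin{theo}
\label{thm.family}
There exist an irreducible surface $U$ over $\overline{\Q}$, an \'etale morphism $U\to\Lambda\times\Lambda$, and a smooth projective family of fourfolds
\[ \cX\to U, \]
such that for every $u\in U(\C)$, with image $(\lambda,\mu)$, the following are equivalent:
\begin{itemize}
\item $\lambda$ and $\mu$ are linked;
\item $\cX_u$ is rational;
\item $\cX_u$ is stably rational;
\item $\CH_0(\cX_u)$ is universally trivial;
\item all integral Hodge classes of degree $4$ on $\cX_u\times E_\mu$ are algebraic.
\end{itemize}
The set of such $u$ and its complement are both dense in $U(\C)$ for the Euclidean topology.
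\end{theo}

\begin{proof}
The chosen bases give an isomorphism $E_\lambda[2]\to E_\mu[2]$. This defines a class $b_{\lambda,\mu}\in H^1(E_\lambda)\otimes H^1(E_\mu)$, varying locally constantly with $(\lambda,\mu)$. By \eqref{eqn.Brproduct}, its Brauer class $\beta_{\lambda,\mu}$ vanishes exactly when $\lambda$ and $\mu$ are linked.

We work first over an algebraic closure of the function field $\overline{\Q}(\lambda,\mu)$. Lemma \ref{lem.Lee}, Proposition \ref{prop.exist}, and resolution of singularities give a smooth del Pezzo fibration of type $(E_\lambda\times E_\mu,\beta_{\lambda,\mu})$. Over a dense open subset of $\PP^2$, its type is witnessed by finitely many data:
\begin{itemize}
\item the finite \'etale triple and double covers, with an open immersion of the former in $E_\lambda\times E_\mu$;
\item the conic fibration over the triple cover, and the contraction to a trivial $\PP^2$-bundle over the double cover;
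\item an equality between the Brauer class of the base of the conic fibration and the image of $b_{\lambda,\mu}$.
\end{itemize}
All of these descend to a finite extension of $\overline{\Q}(\lambda,\mu)$ and spread out over an irreducible $U$, \'etale over $\Lambda\times\Lambda$. After shrinking $U$, we have a smooth projective family $\cX\to U$, each geometric fiber of which is a del Pezzo fibration of type $(E_\lambda\times E_\mu,\beta_{\lambda,\mu})$. The first four conditions are equivalent by Theorem \ref{thm.main}.

For density, write $\lambda=\lambda(\tau)$ with $\tau$ in the upper half-plane. Let $\tau'=(a\tau+c)/d$, with $a$, $d$ odd and positive and $c$ even. Multiplication by $a$ is an isogeny $\C/(\Z+\Z\tau)\to\C/(\Z+\Z\tau')$ that sends $1/2$ to $1/2$ and $\tau/2$ to $\tau'/2$. So $\lambda(\tau)$ and $\lambda(\tau')$ are linked, and such $\tau'$ are dense. The complement of the linked locus is dense by Baire's theorem.

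It remains to treat the last condition. Put $X=\cX_u$. It is deformation equivalent to a rational variety, so it is rationally connected and $\Br(X)=0$. Then $\CH_0(X\times E_\mu)$ is supported on a curve. By \cite{CTV}, the last condition is equivalent to $H^3_{\nr}(\C(X\times E_\mu)/\C,\Q/\Z)=0$, which holds if $X$ is rational. If $\lambda$ and $\mu$ are not linked, Proposition \ref{prop.product} gives a nonzero class in $H^3(\C(X\times E_\mu))$, unramified along every divisor that dominates $E_\mu$. Since $\partial\circ\partial=0$ in the Gersten complex, its residue along a fiber $X\times\{t\}$ lies in $\Br(X)=0$. So the class is unramified over $\C$. By the Merkurjev-Suslin theorem, it remains nonzero with $\Q/\Z$-coefficients.
\end{proof}

\begin{theo}
\label{thm.Fp}
For all but finitely many primes $p$, there is a smooth projective family of fourfolds over an irreducible surface over $\overline{\F}_p$, such that the closed points with rational fiber, and those whose fiber is not retract rational, are both Zariski dense.
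\end{theo}

\begin{proof}
We spread out the data in the preceding proof over a localization of the ring of integers of a number field. For almost all $p$, reduction gives a smooth projective family of del Pezzo fibrations of type $(E_\lambda\times E_\mu,\beta_{\lambda,\mu})$, over an irreducible surface \'etale over $(\Lambda\times\Lambda)_{\overline{\F}_p}$. By Theorem \ref{thm.main}, it suffices to see that linked and unlinked pairs are both Zariski dense. An ordinary $E_\lambda$ has infinitely many nonisomorphic quotients by subgroups of odd order, so $\lambda$ is linked to infinitely many $\mu$. There are infinitely many isogeny classes of elliptic curves over $\overline{\F}_p$, so infinitely many $\mu$ are not linked to $\lambda$.
\end{proof}

\begin{rema}
\label{rem.threefoldbase}
A complex abelian surface that contains a smooth curve of genus $3$ is birationally a triple plane \cite{TY}. The construction in the proof of Theorem \ref{thm.family} thus also gives smooth families over threefolds, quasi-finite over the moduli space of $(1,2)$-polarized abelian surfaces, with $\beta\neq0$ at the geometric generic point. By Theorem \ref{thm.main}, away from the countably many CM points, the stably rational locus is exactly the union of the Humbert surfaces on which $b$ becomes the class of a divisor.
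\end{rema}

\begin{rema}
\label{rem.limits}
Two cases are left open. We do not decide the fibrations with $\beta\neq0$ for abelian surfaces of CM type with no odd-degree isogeny to a product, as Lemma \ref{lem.forms} does not cover them. The method also says nothing about the quadric surface bundles of \cite{HPT}, or the cubic fourfolds of \cite{AHTV}, whose associated covers of the plane have trivial Picard variety.
\end{rema}

\end{document}
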